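# Interior Points of Typical Self-Affine Sets

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Let $T_1,\dots,T_N$ be invertible real $d\times d$ matrices of norm less than $\frac12$. For $a=(a_1,\dots,a_N)\in\mathbb R^{dN}$ put $f_i(x)=T_ix+a_i$. We write $K_a$ for the non-empty compact set with
$$K_a=f_1(K_a)\cup\dots\cup f_N(K_a),$$
and we set
$$\Lambda=|\det T_1|+\dots+|\det T_N|.$$

If $\Lambda<1$, every $K_a$ is null. If $\Lambda>1$, almost every $K_a$ has dimension $d$ ([F],[S]) and positive measure [JPS]. Positive measure does not force an interior point [CJPPS], and it is an open problem whether almost every $K_a$ has one (see [FF], and [PS] for the older self-similar question). The best results we know are those of Feng and Feng [FF]. They obtain interior points when
$$\sum_{i_1,\dots,i_n}\|(T_{i_1}\cdots T_{i_n})^{-1}\|^{-d}\,|\det (T_{i_1}\cdots T_{i_n})|>1$$
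for some $n$, and when the matrices commute and $\sum|\det T_i|^2>1$. Either condition requires $\Lambda>2^d$.

We show that $\Lambda>1$ suffices whenever $d\ge2$ and the matrices are irreducible, meaning that they have no common invariant subspace other than $0$ and $\mathbb R^d$. The good translations then contain an open set of full measure. This settles the problem for all tuples of matrices outside a closed null set. We expect the same answer for reducible tuples, but do not prove it.

The proof produces a recurrent compact set, in the spirit of Moreira and Yoccoz [MY]. We first show that there are $N-d$ overlapping pieces of $K_a$ which move independently with $a$. This lets us repeatedly raise the measure of a bad set to the power $N-d$, until it is empty. A repeated improvement of exponents of this kind occurs in Bourgain's work on $(n,k)$ Besicovitch sets [B].

## §1 Preliminaries

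From now on $d\ge2$, the matrices are fixed and irreducible, and $\Lambda>1$. In particular $N>2^d\ge4$. It suffices to treat $a$ in a ball $\mathcal B$ about the origin. Fix a ball $O\subset\mathbb R^d$ about the origin with $f_i(O)\subset O$ for all $a\in2\mathcal B$.

The notation
$$X\lesssim Y$$
means $X\le CY$, where $C$ depends only on the matrices, on $\mathcal B$, and on objects fixed in the course of a proof. Lebesgue measure is denoted by $|E|$.

Let $\Sigma=\{1,\dots,N\}^{\mathbb N}$, with shift $\sigma$. For a finite word $w$, let $|w|$ be its length, $[w]$ its cylinder, and $T_w,f_w$ the corresponding compositions. Let $\mu$ be the Bernoulli measure
$$\mu[w]=p_w=\Lambda^{-|w|}|\det T_w|.$$
For a finite or infinite word $\omega$, with prefixes $\omega|n$, define $D(\omega):\mathbb R^{dN}\to\mathbb R^d$ by
$$D(\omega)b=\sum_{n\ge0}T_{\omega|n}b_{\omega_{n+1}}.$$
Thus $D(w\tau)=D(w)+T_wD(\tau)$ and $f_w(x)=T_wx+D(w)a$. We put
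$$\pi_b(\omega)=D(\omega)b,\qquad R(\omega,\omega')=D(\omega)-D(\omega'),\qquad L\phi=\Lambda^{-1}\sum_i\phi\circ f_i^{-1}.$$
The operator $L$ depends on $a$, preserves integrals, and has norm one on $L^1$. Fix a Lipschitz probability density $\varphi$ supported in $O$, and a smooth $\zeta\ge0$ supported in $2\mathcal B$ and equal to $1$ on $\mathcal B$.

We begin with the transversality estimate of Falconer [F] and Solomyak [S].

**Lemma 1.1.** *If $u,u'$ have different first letters, the image of $\zeta\,da$ under $R(u,u')$ has a density $h$ which is bounded and Lipschitz, uniformly in $u,u'$.*

*Proof.* Let the first letters be $i$ and $j$, and let $\gamma=\max\|T_k\|<\frac12$. Take $b_i=z$, $b_j=-z$ and the other $b_k$ zero. Then
$$|R(u,u')b-2z|\le\frac{2\gamma}{1-\gamma}|z|.$$
So $R(u,u')$ has a right inverse of bounded norm. Now integrate $\zeta$ over its fibres. ∎

Next we give the usual $L^2$ argument for absolute continuity (compare [JPS],[FF]), with a rate.

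**Lemma 1.2.** *There is $\beta>0$ such that for almost every $a\in\mathcal B$ the measure $\pi_a\mu$ has a density $g_a$, and*
$$\Big\|L^m\phi-g_a\int\phi\Big\|_1\le C_a2^{-\beta m}\operatorname{Lip}(\phi)$$
*for all $m$ and all Lipschitz $\phi$ supported in $O$.*

*Proof.* For finite words with different first letters, a change of variables gives
$$\Lambda^{-|u|-|u'|}\iint\zeta(a)\phi(f_u^{-1}x)\phi(f_{u'}^{-1}x)\,dx\,da=p_up_{u'}\iint\phi(y)\phi(y')h(T_{u'}y'-T_uy)\,dy\,dy'.\tag{1.1}$$
Suppose $|\phi|\le1$, $\int\phi=0$ and $\phi$ is supported in $2O$. If $|u|=|u'|=n$, then subtracting $h(0)$ shows that (1.1) is $O(2^{-n}p_up_{u'})$. Expand $\|L^m\phi\|_2^2$ and sort the pairs of words by the length $k$ of their longest common prefix. We get
$$\int\zeta(a)\|L^m\phi\|_2^2\,da\lesssim\sum_{k=0}^m\Lambda^{-k}2^{k-m}\lesssim\lambda^{2m}$$
for some $\lambda<1$.

Cover $O$ by grid cubes $S_0,S_1,\dots\subset 2O$ of side $\delta$ comparable to $\lambda^{m/(d+1)}$. A function supported in $O$, with mean zero and Lipschitz constant one, is within $O(\delta)$ in $L^1$ of a combination of the $1_{S_j}-1_{S_0}$ with bounded coefficients. Taking the supremum over such functions,
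$$\int_{\mathcal B}\sup_\phi\|L^m\phi\|_1\,da\lesssim\delta+\delta^{-d}\lambda^m\lesssim\lambda^{m/(d+1)}.$$
By Borel–Cantelli, the required estimate holds for functions of mean zero. Applied to $L\varphi-\varphi$, it shows that $L^m\varphi$ converges exponentially fast in $L^1$. The weak limit is $\pi_a\mu$. Finally, apply it to $\phi-\varphi\int\phi$. ∎

We discard the null set of $a$ for which the lemma fails. Define $g_a(x)=\lim L^m\varphi(x)$ if this limit exists and is finite on the whole orbit of $x$ under the group generated by the $f_i$, and $g_a(x)=0$ otherwise. This version is jointly Borel and satisfies $Lg_a=g_a$ everywhere. Hence $K^+=\{g_a>0\}$ is bounded and equals $\bigcup f_i(K^+)$.

The formula
$$\mu_x[w]=\Lambda^{-|w|}g_a(f_w^{-1}x)$$
defines measures on $\Sigma$ with $\mu=\int\mu_x\,dx$. The support of $\mu_x$ is
$$\Sigma_x=\{\tau:\ x\in f_{\tau|n}(K^+)\text{ for all }n\}\subset\pi_a^{-1}(x).$$
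Let $\nu_a$ be the restriction of $\int\mu_x\times\mu_x\,dx$ to pairs with different first letters.

**Corollary 1.3.** *We have $\int_{\mathcal B}\nu_a\,da\lesssim\mu\times\mu$.*

*Proof.* Given $w,w'$ with different first letters, take $\phi=\varphi$ in (1.1) and sum over their extensions by $m$ letters. The sum is $O(p_wp_{w'})$. Let $m\to\infty$ and use Fatou's lemma. ∎

We say that finite words $w_1,\dots,w_k$ *overlap* if $\bigcap f_{w_j}(K^+)$ has positive measure. A tuple of infinite words is a *coincidence* if their prefixes of every length overlap. Since $K^+=\bigcup f_i(K^+)$, overlapping words always extend to a coincidence. For almost every $x$, all tuples from $\Sigma_x$ are coincidences.

**Lemma 1.4.** *If $w_1,\dots,w_k$ overlap and $v_1,\dots,v_l$ overlap, then $wv_1,\dots,wv_l,w_2,\dots,w_k$ overlap for some extension $w$ of $w_1$.*

*Proof.* Let $E=\bigcap f_{w_j}(K^+)$ and $E'=\bigcap f_{v_j}(K^+)$. The set of $\tau$ with $\pi_a(w_1\tau)\in E$ has positive measure. By ergodicity, almost every $\tau$ has a shift lying in $\pi_a^{-1}(E')$. So for some word $u$, a set of $\tau'$ of positive measure satisfies $\pi_a(\tau')\in E'$ and $\pi_a(w_1u\tau')\in E$. Absolute continuity gives $|f_{w_1u}(E')\cap E|>0$. ∎

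We call this operation *grafting* onto $w_1$. The next lemma is a variant of an observation of Flanders [Fl] about matrices of bounded rank.

**Lemma 1.5.** *Let $Z_n\to Z$ be subspaces of $\mathbb R^{dN}$, let $R_n\to R$ and $\Delta_n\to\Delta$ be linear maps to $\mathbb R^d$, and let $S_n\to0$ be invertible matrices. Put $\tilde R_n=R_n+S_n\Delta_n$. Suppose that $RZ$, $R_nZ_n$ and $\tilde R_nZ_n$ all have the same dimension, and that $S_n^{-1}R_nZ_n\to U$. Then*
$$\Delta(Z\cap\ker R)\subset U\qquad\text{and}\qquad S_n^{-1}\tilde R_nZ_n\to U.$$

*Proof.* As the rank is constant, any $b\in Z\cap\ker R$ is a limit of vectors $b_n\in Z_n\cap\ker\tilde R_n$. Then $\Delta_nb_n=-S_n^{-1}R_nb_n$, which gives the first claim.

For the same reason, a unit vector $y\in S_n^{-1}R_nZ_n$ satisfies $S_ny=R_nb$ for some $b\in Z_n$ with $|b|\lesssim\|S_n\|$. Thus $S_n^{-1}\tilde R_nb=y+o(1)$, which gives the second. ∎

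We also need the measurable Pexider equation on a set of positive measure. The proof is the familiar majority argument of [BLR].

**Lemma 1.6.** *Let $Y$ be a Euclidean space and $t:\Sigma\to Y$ a Borel map with absolutely continuous law. Let $G,\phi_1,\phi_3$ be Borel maps to $\mathbb R^d$ such that*
$$\phi_1(s)+G(\tau)=\phi_3(s+t(\tau))$$
*on a set of positive measure in $Y\times\Sigma$. Then $G$ agrees with an affine function of $t$ on a set of positive measure.*

*Proof.* For $s_0\in Y$, let $E_0$ be the set of $\tau$ for which $(s_0,\tau)$ is a solution. By Cauchy–Schwarz and Fubini, we can choose $s_0$ so that the solutions in $Y\times E_0$ have positive measure. On $E_0$ we have $G=\phi_2\circ t$, where $\phi_2(y)=\phi_3(s_0+y)-\phi_1(s_0)$.

Let $Y_0$ be the set where the image of $\mu|_{E_0}$ under $t$ has positive density. Then
$$E=\{(s,y)\in Y\times Y_0:\ \phi_1(s)+\phi_2(y)=\phi_3(s+y)\}$$
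has positive measure, so it fills 99% of some product of cubes $I\times I'$.

For small $h$, both $(s+h,y)$ and $(s,y+h)$ lie in $E$ for at least 90% of $(s,y)\in I\times I'$. Fixing a suitable $s$, we find a unique value $\Psi(h)$ such that
$$y+h\in Y_0,\qquad\phi_2(y+h)-\phi_2(y)=\Psi(h)$$
for at least 90% of $y\in I'$. The function $\Psi$ is measurable and additive near zero, hence linear there. By Fubini, for some $y$ the last display holds for a set of $h$ of positive measure. ∎

**Lemma 1.7.** *Fix $a$. Consider those $b$ for which, for some non-zero row vector $\eta$, the function $\eta\pi_b$ agrees with an affine function of $\pi_a$ on a set of positive measure. All such $b$ lie in one subspace of dimension at most $2d$.*

*Proof.* Suppose $\eta\pi_b+\eta'\pi_a$ is constant on a set of positive measure. Choose cylinders $[w]$ in which the density of this set tends to one. Then $\eta T_w\pi_b+\eta'T_w\pi_a$ is constant on sets of measure tending to one.

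Normalizing and passing to a limit, we obtain $(\eta_0,\eta_0')\ne0$ such that $\eta_0\pi_b+\eta_0'\pi_a$ is constant almost everywhere, and so everywhere by continuity. Since $K_a$ is not contained in a hyperplane, $\eta_0\ne0$.

The row vectors $\eta$ for which $\eta\pi_b$ is an affine function of $\pi_a$ on all of $\Sigma$ therefore form a non-zero subspace. Evaluating at $i\tau$ shows that it is invariant under $\eta\mapsto\eta T_i$. By irreducibility, $\pi_b=M\pi_a+c$ for a matrix $M$ and a vector $c$. Evaluating at $i\tau$ again gives
$$MT_i=T_iM,\qquad b_i=Ma_i+c-T_ic.$$
By Schur's lemma, a non-zero matrix commuting with every $T_i$ is invertible. So $M$ lies in a space of dimension at most $d$, and $c$ contributes $d$ more. ∎

## §2 Overlaps in general position

In this section we find many overlapping pieces which can be moved independently.

For a subspace $Z\subset\mathbb R^{dN}$, let $\rho(Z)$ be the largest dimension of $R(\omega,\omega')Z$ over coincidences $(\omega,\omega')$. Let $\rho^*(Z)$ be the largest dimension of $\sum_jR(\tau_j,\tau_1)Z$ over coincidences $(\tau_1,\dots,\tau_l)$ of any size. Clearly $\rho\le\rho^*$. Since rank is lower semicontinuous, both can be read off from finite overlapping words, so they are Borel functions of $(a,Z)$.

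**Lemma 2.1.** *If a coincidence $(\omega,\omega')$ attains $\rho(Z)$, then*
$$\rho^*(Z\cap\ker R(\omega,\omega'))\le\rho(Z).$$

*Proof.* Let $(\tau_1,\dots,\tau_l)$ be a coincidence. Graft the words $\tau_j|n$ onto $\omega|n$ and extend. This gives a coincidence $(w_n\tau_1^n,\dots,w_n\tau_l^n,\omega^n)$, where $w_n$ extends $\omega|n$, $\tau_j^n\to\tau_j$ and $\omega^n\to\omega'$.

Put $R_n=R(w_n\tau_1^n,\omega^n)$. The maps
$$R(w_n\tau_j^n,\omega^n)=R_n+T_{w_n}R(\tau_j^n,\tau_1^n)$$
tend to $R(\omega,\omega')$. By maximality they eventually have rank exactly $\rho(Z)$ on $Z$. Along a subsequence, $T_{w_n}^{-1}R_nZ$ tends to a space $U$ of dimension $\rho(Z)$. By Lemma 1.5, every $R(\tau_j,\tau_1)$ maps $Z\cap\ker R(\omega,\omega')$ into $U$. ∎

The next lemma is the main step. As $a$ varies, two small pieces slide across each other, and any relation which survives the sliding must be affine.

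**Lemma 2.2.** *For almost every $a$ there is no $Z$ with*
$$\rho(Z)=\rho^*(Z)<d\qquad\text{and}\qquad\dim Z>2d+\rho(Z).$$

*Proof.* Suppose otherwise. By measurable selection and Lusin's theorem, there is a compact $\mathcal A\subset\mathcal B$ of positive measure on which such a space $Z(a)$ can be chosen continuously, with constant dimension and a constant value $\rho$.

*Step 1: a field of subspaces.* Let $U(a,x)$ be the span of the spaces $R(\tau,\tau')Z(a)$ with $\tau,\tau'\in\Sigma_x$. Let $P(a,x)$ be the orthogonal projection onto $U(a,x)^\perp$. These are Borel functions. When $x=\pi_a(\tau)$ we also write $U(a,\tau)$ and $P(a,\tau)$.

Since $\rho^*=\rho$, we have $\dim U\le\rho$ almost everywhere, with equality on a subset of $K^+$ of positive measure. Also $U(a,f_wx)\supset T_wU(a,x)$. Ergodicity now gives, for almost every $x\in K^+$ and all $w$,
$$\dim U(a,x)=\rho,\qquad U(a,f_wx)=T_wU(a,x).$$
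The vectors lying in almost every $U(a,x)$ thus form a proper invariant subspace, which must be zero. Therefore
$$\bar P(a)=\int P(a,\tau)\,d\mu(\tau)$$
is positive definite.

Some coincidence with different first letters attains $\rho$. If $\rho>0$, delete the common prefix of an extremal pair. If $\rho=0$, note that two letters overlap because $\Lambda>1$. Hence we can choose a compact set $\Omega$ of triples $(a,\omega,\omega')$, with $a\in\mathcal A$ and $\omega_1\ne\omega_1'$, which has positive measure for $d\nu_a\,da$ and on which $R=R(\omega,\omega')$ satisfies
$$Ra=0,\qquad\dim RZ(a)=\rho,\qquad RZ(a)=T_{\omega|n}U(a,\sigma^n\omega)\ \text{ for all }n.\tag{2.1}$$
Let $\mathbb P$ be the normalized restriction of $d\nu_a\,da$ to $\Omega$.

*Step 2: magnification.* Given $n\ge1$, write $\omega=w\tau$ and $\omega'=w'\tau'$. Here $|w|=n$, and $w'$ is the shortest prefix of $\omega'$ for which
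$$A=T_w^{-1}T_{w'}$$
has norm at most one. Then $\|A\|\gtrsim1$, and $|w'|\to\infty$ uniformly as $n\to\infty$. We use two facts.

(i) Fix a finite Borel partition of $\mathcal A$. Under $\mathbb P$, the joint law of (cell containing $a$, $w$, $w'$) and $(\tau,\tau')$ differs by $o(1)$ in total variation from the product of its first marginal with $\mu^2$.

(ii) The probability that $(a,\tau)\in E$ tends to zero with the $da\times\mu$ measure of $E$, uniformly in $n$.

For (i), Corollary 1.3 shows that on each cell the law of $(\omega,\omega')$ has a density with respect to $\mu^2$. Approximate it in $L^1$ by a function of finitely many letters. For (ii), the law of $(a,\omega)$ is absolutely continuous with respect to $da\times\mu$, which the shift preserves.

Approximate $P(a,\tau)$ in $L^1$ by uniformly bounded functions depending on $a$ only through a finite partition. Then (i) and (ii) give
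$$\int\operatorname{tr}\big(A^*P(a,\tau)A\big)\,d\mathbb P=\int\operatorname{tr}\big(A^*\bar P(a)A\big)\,d\mathbb P+o(1).$$
The integral on the right is bounded away from zero. So for some $\kappa>0$ and all large $n$, we have $\|P(a,\tau)A\|\ge\kappa$ with probability at least $4\kappa$.

By Lusin's theorem and (ii), there is a compact $X\subset\mathcal A\times\Sigma$ with $\mathbb P\{(a,\tau)\notin X\}\le\kappa$ for all $n$, on which $U$ is continuous, $g_a(\pi_a\tau)$ is bounded, and $\tau\in\Sigma_{\pi_a\tau}$. Let $\Omega_n\subset\Omega$ be the event
$$(a,\tau)\in X,\qquad\|P(a,\tau)A\|\ge\kappa.$$
It has probability at least $3\kappa$.

*Step 3: many pairs with the same parameter.* Let $E(a,w,w')$ be the set of $\tau'$ such that $(a,w\tau,w'\tau')\in\Omega_n$ for some $\tau$. Recall that $\mu_x[w]=\Lambda^{-n}g_a(f_w^{-1}x)$ and that $g_a$ is bounded on $X$. So the section of $\Omega_n$ at $a$ meets $[w]\times[w']$ in a set of $\nu_a$ measure
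$$\lesssim\Lambda^{-n}p_{w'}\,\mu(E(a,w,w')).$$
If $E(a,w,w')$ is non-empty, then $R(w,w')a\in T_w(2\bar O)$. By Lemma 1.1, this confines $a$ to a set of measure $\lesssim|\det T_w|=\Lambda^np_w$.

Summing over $(w,w')$, we see that the part of $\Omega_n$ where $\mu(E(a,w,w'))<\kappa'$ has probability $\lesssim\kappa'$. Fix $\kappa'>0$ so that the remaining part has probability at least $2\kappa$.

Partition $\mathcal A$ into finitely many cells of diameter at most $1/k$, and take $n\ge k$ large. By (i), there are a cell and a pair $(w,w')$ for which that remaining part projects onto a set of $(\tau,\tau')$ of $\mu^2$ measure at least $\kappa$. Let $H_k$ be the set of $(\tau,\tau',\tilde\tau')$ such that
$$(a,w\tau,w'\tau')\in\Omega_n\quad\text{and}\quad(a,w\tilde\tau,w'\tilde\tau')\in\Omega_n\tag{2.2}$$
for some $\tilde\tau$ and some $a$ in this cell. Then $\mu^3(H_k)\ge\kappa\kappa'$.

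*Step 4: the limit.* Pass to a subsequence of $k$ along which the cells tend to a point $a_0$, the words $w,w'$ tend to $\omega_0,\omega_0'$, and $A\to A_0$. Then $(a_0,\omega_0,\omega_0')\in\Omega$, so
$$Z_0=Z(a_0)\cap\ker R(\omega_0,\omega_0')$$
has dimension greater than $2d$.

The set $H$ of triples lying in infinitely many $H_k$ has positive measure. Take a triple in $H$, and a further subsequence along which the words $\tilde\tau$ in (2.2) converge. We denote the limit by $\tilde\tau$ as well. Before the limit we have
$$R(w\tilde\tau,w'\tilde\tau')=R(w\tau,w'\tau')+T_w\big(R(\tilde\tau,\tau)-AR(\tilde\tau',\tau')\big).$$
Apply (2.1), Lemma 1.5 with $S_n=T_w$, and the continuity of $U$ on $X$. With $\Delta=R(\tilde\tau,\tau)-A_0R(\tilde\tau',\tau')$, we obtain
$$\Delta a_0=0,\qquad\Delta Z_0\subset U(a_0,\tau)=U(a_0,\tilde\tau),\qquad P(a_0,\tau)A_0\ne0.\tag{2.3}$$
Moreover, $(a_0,\tau)$ and $(a_0,\tilde\tau)$ belong to $X$.

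*Step 5: the contradiction.* Fix $b\in Z_0$, and write $P(x)=P(a_0,x)$ and $t=A_0\pi_{a_0}$. By the definition of $U$, the vector
$$F(x)=P(x)\pi_b(\tau)$$
does not depend on the choice of $\tau\in\Sigma_x$. Put $F=0$ off $K^+$.

By (2.3) and absolute continuity, a set of $(x,\tau',\tilde\tau')$ of positive $dx\times\mu^2$ measure satisfies
$$P(\tilde x)=P(x),\qquad P(x)A_0\ne0,\qquad F(\tilde x)-F(x)=P(x)A_0\big(\pi_b(\tilde\tau')-\pi_b(\tau')\big),$$
where $\tilde x=x+t(\tilde\tau')-t(\tau')$.

The law of $t$ is absolutely continuous on $Y=A_0\mathbb R^d$. By Fubini, fix $\tau'$ and a coset of $Y$ so that these relations hold for a set of $(x,\tilde\tau')$ of positive measure, with $x$ in the coset. If the section at $x$ has positive measure, then $P$ takes the value $P(x)$ on a subset of the coset of positive measure. Only countably many values can do this. So we may also assume that $P(x)$ is a fixed matrix $P_*$.

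Lemma 1.6 now shows that $P_*A_0\pi_b$ agrees with an affine function of $\pi_{a_0}$ on a set of positive measure, where $P_*A_0\neq0$. As $b\in Z_0$ was arbitrary, Lemma 1.7 gives $\dim Z_0\le2d$, a contradiction. ∎

**Corollary 2.3.** *For almost every $a$, every $Z$ of dimension greater than $d(d+1)$ has $\rho(Z)=d$.*

*Proof.* Suppose $\rho(Z)<d$. As long as $\rho(Z)<\rho^*(Z)$, replace $Z$ by the subspace in Lemma 2.1. This lowers $\rho^*$, so the process stops. The successive losses of dimension are strictly decreasing and at most $d-1$. The final space therefore has $\rho=\rho^*<d$ and
$$\dim Z-\rho(Z)>d(d+1)-\tfrac12d(d-1)-(d-1)\ge2d.$$
Lemma 2.2 excludes this. ∎

Put
$$r=N-d.$$
Call words $v_1,\dots,v_r$ *independent* if the maps
$$b\mapsto\big(R(u_j,u_1)b\big)_{j=2}^r\in\mathbb R^{d(r-1)}\tag{2.4}$$
have uniformly bounded right inverses as the $u_j$ range over all extensions of the $v_j$. This property does not involve $a$. It survives extending the words and adding a common prefix.

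**Corollary 2.4.** *For almost every $a$ and every $\epsilon>0$, there is a finite list $W$ of overlapping words such that any sublist with more than $\epsilon\,\#W$ members contains $r$ independent words.*

*Proof.* We first build, by induction on $k\le r$, a coincidence $(\omega_1,\dots,\omega_k)$ for which the maps $R(\omega_j,\omega_1)$, $2\le j\le k$, are jointly surjective. The case $k=1$ is empty.

If $k<r$, their common kernel $Z$ has dimension $d(N-k+1)>d(d+1)$. Corollary 2.3 gives a coincidence with $R(\tau_2,\tau_1)Z=\mathbb R^d$. Graft long prefixes of $\tau_1,\tau_2$ onto a long prefix of $\omega_1$, and extend. The old maps change arbitrarily little. The new one is an invertible matrix times a map arbitrarily close to $R(\tau_2,\tau_1)$. This completes the induction.

Long prefixes of the final coincidence are overlapping independent words $v_1,\dots,v_r$. Start with the empty word, and in each of $\ell$ rounds graft $v_1,\dots,v_r$ onto every word of the current list in turn. We obtain $r^\ell$ overlapping words.

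A sublist with no $r$ independent words contains at most $r-1$ children of each parent, and its parents again include no $r$ independent words. So it has at most $(r-1)^\ell$ members. Take $\ell$ large. ∎

## §3 Interior points

We now use these overlaps to fill the holes of $K_a$.

**Theorem 3.1.** *Let $d\ge2$, and let $T_1,\dots,T_N$ be an irreducible family of invertible matrices with $\|T_i\|<\frac12$ and $\sum|\det T_i|>1$. Then $K_a$ has non-empty interior for all $a$ in an open subset of $\mathbb R^{dN}$ of full measure.*

*Proof.* We show that for almost every $a$ there are a non-empty bounded open set $V$ and finitely many non-empty words $u$ with
$$\overline V\subset\bigcup_uf_u(V).\tag{3.1}$$
Iterating (3.1) gives $V\subset K_a$. By compactness, (3.1) persists under small changes of the translations and of the matrices. Suppose then that it fails on a subset of $\mathcal B$ of positive measure.

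*Choice of constants.* Let $Q=2^{1-d}N$ and $q=\log_2Q$. Since $N>4$,
$$q+1=\log_2N-d+2<N-d=r.\tag{3.2}$$
We have $\|T_i^{-1}\|\le\|T_i\|^{d-1}/|\det T_i|<2^{1-d}/p_i$, whence $\sum p_i\log\|T_i^{-1}\|<\log Q$. Call a word $u$ of length $m$ *typical* if $\|T_u^{-1}\|\le Q^m$. By Chernoff's inequality, the other words have total weight $\lesssim2^{-\beta'm}$ for some $\beta'>0$.

Let $C_0=N\max\|T_i^{-1}\|$. Choose $0<\theta<1$ with $C_0^\theta\le2^{\beta/2}$, and put $\beta_0=\frac12\min(\beta',\beta/2,\theta\beta)$. Fix $r'$ with $q+1<r'<r$, and define
$$s(t)=\lceil qt+3\log_2C_0+1\rceil,\qquad t_0=1,\qquad t_{j+1}=t_j+s(t_j),\qquad\beta_j=(r')^j\beta_0.$$
As $t_j\lesssim(q+1)^j$, we can choose $J$, and then $\epsilon>0$, such that
$$\beta_J>d\,s(t_J),\qquad(3J+2)\,t_J\,\epsilon<\tfrac14.\tag{3.3}$$

There are only countably many finite lists of words. So we can fix a set $\mathcal A\subset\mathcal B$ of positive measure, a list $W$ and a number $c>0$ with the following properties on $\mathcal A$. Condition (3.1) fails, $W$ is as in Corollary 2.4, the constants $C_a$ of Lemma 1.2 are bounded, and
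$$\big|\{x:\ \min_{w\in W}g_a(f_w^{-1}x)\ge2c\}\big|\ge2c.$$
All these objects stay fixed while $m\to\infty$.

*A random walk on preimages.* Let $\tilde g=L^{\lfloor\theta m\rfloor}\varphi$. Fix a Lipschitz $\chi:\mathbb R\to[0,1]$ which vanishes below $c$ and equals one above $2c$. Put
$$\psi(x)=\chi\Big(\min_{w\in W}\tilde g(f_w^{-1}x)\Big).$$
This is supported in $O$. It has Lipschitz constant $\lesssim C_0^{\theta m}$ as a function of $(x,a)\in\mathbb R^d\times2\mathcal B$. For $a\in\mathcal A$ and large $m$ we have $\int\psi\ge c$.

Define
$$L_m\phi=\Lambda^{-m}\sum_{u\text{ typical}}\phi\circ f_u^{-1},\qquad M\phi(x)=\frac1{\#W}\sum_{w\in W}\frac{L_m(\psi\phi)(f_w^{-1}x)}{\max\big(c^2/2,\ L_m\psi(f_w^{-1}x)\big)}.$$
The operator $M$ is positive and $M1\le1$. Its outputs are supported in $O$, and $\|M\phi\|_1\lesssim\|\psi\phi\|_1$. It describes a random walk on preimages which may be killed. The probability of surviving exactly $t$ steps is
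$$e_t=M^t(1-M1),\qquad0\le e_t\le1.$$

For $a\in\mathcal A$, Lemma 1.2 and the choice of $\beta_0$ give
$$\Big\|L_m\psi-\tilde g\int\psi\Big\|_1\lesssim2^{-2\beta_0m}.$$
If $\psi(x)e_0(x)>0$, then at one of the points $f_w^{-1}x$ we have both $L_m\psi<c^2/2$ and $\tilde g\int\psi\ge c^2$. Consequently
$$\|\psi e_0\|_1+\sum_{t=1}^{t_J}\|e_t\|_1\lesssim2^{-2\beta_0m}.\tag{3.4}$$

Next we bound Lipschitz constants in $(x,a)$. The function $M\phi(x)$ is a combination of $O(N^m)$ values $\phi(f_{wu}^{-1}x)$. The coefficients are non-negative, have sum at most one, and each has Lipschitz constant $\lesssim C_0^{2m}$. Since $u$ is typical, for $0\le\phi\le1$ we get
$$\operatorname{Lip}(M\phi)\lesssim Q^m\operatorname{Lip}(\phi)+C_0^{3m}.$$
Thus, for $t\le t_J$ and large $m$,
$$\operatorname{Lip}(e_t)\le\epsilon\,2^{s(t)m}.\tag{3.5}$$

*Improving the exponent.* We claim that for $0\le j\le J$, and for all $a\in\mathcal A$ outside a set of measure $o(1)$,
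$$\big|\{x:\ e_{t_j}(x,a)>(3j+1)\epsilon\}\big|\le2^{-\beta_jm}.\tag{3.6}$$
For $j=0$ this follows from (3.4). Assume it for some $j<J$, and put $s=s(t_j)$ and $\delta=2^{-sm}$.

Divide parameter space into cubes $S$ of diameter $\delta$. Keep those which contain a parameter $a_S\in\mathcal A$ satisfying (3.6), and let $B_S\subset O$ be the set in (3.6) at $a_S$. By (3.5), throughout $S$ we have $e_{t_j}\le(3j+2)\epsilon+1_{B_S}$. Therefore
$$e_{t_{j+1}}\le(3j+2)\epsilon+M^s1_{B_S}.\tag{3.7}$$
The gain is that $B_S$ does not move as $a$ ranges over $S$.

Splitting according to the first choice of $w$, write $M^s1_{B_S}$ as the average of functions $h_w$, $w\in W$. They satisfy $0\le h_w\le1$ and
$$h_w(x,a)\lesssim\sum_u\Lambda^{-|u|}1_{B_S}(f_u^{-1}x),$$
where $u$ runs over the extensions of $w$ with $sm\le|u|\le sm+O(1)$. If $M^s1_{B_S}>2\epsilon$ at a point, then more than $\epsilon\,\#W$ of the $h_w$ exceed $\epsilon$ there. Hence $h_{w_1}\cdots h_{w_r}>\epsilon^r$ for some independent $w_1,\dots,w_r$.

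Fix independent $w_1,\dots,w_r$ and extensions $u_1,\dots,u_r$ as above. Consider the pairs $(x,a)$ with $a\in S$ and $x\in f_{u_i}(B_S)$ for every $i$. In terms of $y=x-D(u_1)a$, these conditions read
$$y\in T_{u_1}B_S,\qquad R(u_i,u_1)a\in y-T_{u_i}B_S\quad(2\le i\le r).$$
By (2.4), they define a set of measure
$$\lesssim\delta^{dN-d(r-1)}\,|B_S|^r\prod_i|\det T_{u_i}|.$$
Since $\|T_{u_i}\|\le\delta$, this set is empty unless $|R(u_i,u_1)a|\lesssim\delta$ on $S$ for every $i$. By (2.4) again, that happens for $\lesssim\delta^{d(r-1)-dN}$ cubes. Summing first over cubes and then over words, we obtain
$$\sum_S\int_S\int h_{w_1}\cdots h_{w_r}\,dx\,da\lesssim2^{-r\beta_jm}\sum_{u_1,\dots,u_r}p_{u_1}\cdots p_{u_r}\lesssim2^{-r\beta_jm}.$$
As $\beta_{j+1}<r\beta_j$, Markov's inequality and (3.7) prove (3.6) for $j+1$.

*Conclusion.* Take $m$ large and $a\in\mathcal A$ satisfying (3.6) for $j=J$. Put $t=t_J$. If $e_t$ exceeded $(3J+2)\epsilon$ anywhere, then by (3.5) the set in (3.6) would contain a ball of radius $2^{-s(t)m}$. By (3.3) it is too small for this. So $e_t\le(3J+2)\epsilon$ everywhere, and the same holds for every $e_i=M^{i-t}e_t$ with $i\ge t$.

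Let
$$\Phi=M^t1=1-e_0-\dots-e_{t-1},\qquad V=\{x:\ \Phi(x)>\tfrac12\}.$$
The set $V$ is open and bounded. It is non-empty by (3.4), because $\int\psi\ge c$. By (3.3),
$$\Phi-M^t\Phi=e_t+\dots+e_{2t-1}<\tfrac14.$$
Hence for $x\in\overline V$,
$$M^t\big(\Phi-\tfrac12\big)(x)>\Phi(x)-\tfrac14-\tfrac12\Phi(x)\ge0.$$
The left side is a combination, with non-negative coefficients, of the values $\Phi(f_u^{-1}x)-\frac12$ over a fixed finite set of non-empty words. So one of the points $f_u^{-1}x$ lies in $V$. This is (3.1), contrary to the choice of $\mathcal A$. ∎

**Corollary 3.2.** *Let $d\ge2$. Among all systems $(T_i,a_i)_{i\le N}$ with $T_i$ invertible, $\|T_i\|<\frac12$ and $\sum|\det T_i|>1$, those whose attractor has non-empty interior contain an open dense set of full measure.*

*Proof.* The reducible tuples form a null set, and (3.1) is an open condition on the whole system. Apply Fubini's theorem. ∎

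## References

[B] Bourgain, J., *Besicovitch type maximal operators and applications to Fourier analysis*, Geom. Funct. Anal. **1** (1991), 147–187.

[BLR] Blum, M., Luby, M., and Rubinfeld, R., *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. **47** (1993), 549–595.

[CJPPS] Csörnyei, M., Jordan, T., Pollicott, M., Preiss, D., and Solomyak, B., *Positive-measure self-similar sets without interior*, Ergodic Theory Dynam. Systems **26** (2006), 755–758.

[F] Falconer, K.J., *The Hausdorff dimension of self-affine fractals*, Math. Proc. Cambridge Philos. Soc. **103** (1988), 339–350.

[FF] Feng, D.-J. and Feng, Z., *Typical self-affine sets with non-empty interior*, Asian J. Math. **27** (2023).

[Fl] Flanders, H., *On spaces of linear transformations with bounded rank*, J. London Math. Soc. **37** (1962), 10–16.

[JPS] Jordan, T., Pollicott, M., and Simon, K., *Hausdorff dimension for randomly perturbed self affine attractors*, Comm. Math. Phys. **270** (2007), 519–544.

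[MY] Moreira, C.G. and Yoccoz, J.-C., *Stable intersections of regular Cantor sets with large Hausdorff dimensions*, Ann. of Math. (2) **154** (2001), 45–96.

[PS] Peres, Y. and Solomyak, B., *Problems on self-similar sets and self-affine sets: an update*, in Fractal Geometry and Stochastics II, Birkhäuser, 2000, 95–106.

[S] Solomyak, B., *Measure and dimension for some fractal families*, Math. Proc. Cambridge Philos. Soc. **124** (1998), 531–546.
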